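\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\A{{\mathbb{A}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\O{{\mathcal{O}}}
\def\X{{\mathcal{X}}}
\def\fC{{\mathfrak{C}}}
\def\fX{{\mathfrak{X}}}
\def\fY{{\mathfrak{Y}}}
\def\CH{{\mathrm{CH}}}
\def\NS{{\mathrm{NS}}}
\def\reg{{\mathrm{reg}}}
\def\div{{\mathrm{div}}}
\def\integral{{\mathrm{int}}}
\def\e{\varepsilon}

\begin{document}
\title{Integral higher Chow cycles on surfaces of minimal Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the surjectivity part of Beilinson's conjecture on integral $(2,1)$-cycles for a Zariski dense set of $K3$ surfaces of degree $2$ over $\Q$ with geometric Picard number $1$. We prove the same for elliptic surfaces of every positive geometric genus. The predicted rank is positive in all these cases, and it is unbounded for the elliptic surfaces. We also show that, for every $d\ge5$, the surfaces of degree $d$ in $\P^3$ over $\overline\Q$ which have Picard number $1$ and carry an integral indecomposable cycle are Zariski dense. All cycles are supported on nodal curves.
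\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective surface. The higher Chow group $\CH^2(X,1)$ contains the products of divisors with constants, and a cycle is called \textit{indecomposable} if no multiple of it is a sum of such products. A main reason for seeking indecomposable cycles is Beilinson's conjecture \cite{Bei}, which is a form of Dirichlet's unit theorem for $X$. Suppose that $X$ is defined over $\Q$, and let $\CH^2(X,1)_\integral\subset\CH^2(X,1)_\Q$ be the space of cycles which extend to a regular proper model over $\Z$. The conjecture says that the regulator map
\begin{equation}\label{Bmap}
\reg:\CH^2(X,1)_\integral\otimes\R\longrightarrow H^{1,1}(X)^-/\NS(X)_\R
\end{equation}
is bijective. Here $H^{1,1}(X)^-$ is the space of real $(1,1)$-classes which change sign under complex conjugation on $X(\C)$. The dimension $\delta(X)$ of the target is the expected order of vanishing of $L(H^2(X),s)$ at $s=1$.

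Over $\C$, indecomposable cycles are known on many families of $K3$ surfaces; see \cite{Mul}, \cite{CL05}, \cite{MS}, \cite{Sre}. Our starting point is the paper of Sato \cite{Sat}, who obtained two independent cycles from a pair of bitangents of a plane quartic. His theorem concerns a very general member of the family. Results of this kind do not decide whether a cycle is integral, and the cycles in question typically fail to be so at the primes where their supporting curves break up.

On the arithmetic side, the classical evidence comes from modular varieties, beginning with products of modular curves (\cite{Bei}, \cite{Sch00}). Asakura \cite{Asa13} found indecomposable cycles on certain special elliptic surfaces over $\Q$, and A'Campo, Bekki and Horawa \cite{ABH} recently studied a rank two case on self-products of curves. For $K_2$ of curves, Dokchitser, de Jeu and Zagier \cite{DJZ} and Liu and de Jeu \cite{LdJ} found special families with as many integral elements as the conjecture requires.

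In this paper, we prove that (\ref{Bmap}) is surjective on Zariski dense subsets of entire moduli spaces. By an elliptic surface of height $n$ we mean a smooth Weierstrass fibration over $\P^1$ with $p_g=n-1$. These have a moduli space of dimension $10n-2$ (\cite{Mir}), and they are $K3$ surfaces when $n=2$.

\begin{thm}[Theorems \ref{K3thm} and \ref{ellthm}]\label{main1}\leavevmode
\begin{enumerate}[\rm(1)]
\item The moduli space of $K3$ surfaces of degree $2$ contains a Zariski dense set of surfaces $X$ over $\Q$ such that $X$ has geometric Picard number $1$, $\delta(X)=1$, and $(\ref{Bmap})$ is surjective.
\item Let $n\ge2$ and $1\le r\le n+1$. The moduli space of elliptic surfaces of height $n$ contains a Zariski dense set of surfaces $X$ over $\Q$ such that $X$ has geometric Picard number $2$, $\delta(X)=r$, and $(\ref{Bmap})$ is surjective.
\end{enumerate}
In particular, $\dim_\Q\CH^2(X,1)_\integral\ge\delta(X)$ for all these surfaces.
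\end{thm}

As far as we know, (1) gives the first $K3$ surfaces of geometric Picard number $1$ for which this inequality is proved with $\delta(X)>0$.

For surfaces of degree $d\ge5$ in $\P^3$ there is no generic cycle to specialize. On a very general such surface, the regulator of every $(2,1)$-cycle is a multiple of the hyperplane class (\cite{Mul}, \cite{CL02}). Beilinson's conjecture nevertheless predicts integral indecomposable cycles on all those defined over $\overline\Q$. We confirm this on a Zariski dense set.

\begin{thm}[Theorem \ref{P3thm}]\label{main2}
Let $d\ge5$. The space of surfaces of degree $d$ in $\P^3$ contains a Zariski dense set of smooth surfaces $X$ over number fields such that $X$ has geometric Picard number $1$ and carries an integral $(2,1)$-cycle whose regulator is not a multiple of the hyperplane class.
\end{thm}

We do not prove the injectivity of (\ref{Bmap}) or the formula for the leading term of the $L$-function, and our method does not apply to an arbitrary given surface.

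The proofs follow the pattern of \cite{LdJ}, which combines an integrality criterion with a limit formula. We use pencils $X_\e$ containing a fixed nodal curve, where $X_0$ is singular at the node. The regulator of the cycle attached to the node grows like $\log|\e|$. On the other hand, the cycle is integral when $1/\e$ is a sufficiently divisible integer. Both properties hold for $\e=1/m$, and our pencils sweep out the moduli spaces.

Two further arguments are needed. For Theorem \ref{main1}, the number of cycles must equal $\delta(X)$. This number is determined by the Euler characteristic of $X(\R)$, and we construct real nodal surfaces for which it has exactly the required value. For Theorem \ref{main2}, the two branches of the node must differ by a torsion point, and the curve must remain irreducible modulo every prime. We find a Zariski dense collection of components of the torsion locus whose closures all contain the curve $y^{d-1}z=x^d$. This allows us to apply Rumely's theorem to each of them.

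Section 2 collects preliminaries. Section 3 contains the integrality criterion and the limit formula. Sections 4, 5 and 6 treat $K3$ surfaces of degree $2$, elliptic surfaces, and surfaces in $\P^3$, respectively.

\section{Preliminaries}
All number fields are taken inside $\C$.

\subsection{Integral higher Chow cycles}
Let $X$ be a smooth projective surface over a field. An element of $\CH^2(X,1)$, or a \textit{$(2,1)$-cycle}, is given by a finite sum $\xi=\sum_j(C_j,f_j)$. Here $C_j\subset X$ is an integral curve, $f_j$ is a non-zero rational function on $C_j$, and $\sum_j\div(f_j)=0$ on $X$.

Suppose that the base field is a number field $K$. Let $\fX$ be a projective flat model of $X$ over $\O_K$. By Cossart and Piltant (\cite{CP}, Theorem 1.1), there is a proper birational morphism $\fY\to\fX$ from a regular scheme which is an isomorphism over the regular locus of $\fX$. The \textit{integral part} $\CH^2(X,1)_\integral$ is the image of
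\[
K_1(\fY)_\Q\longrightarrow K_1(X)_\Q\xrightarrow{\ \mathrm{ch}_2\ }\CH^2(X,1)_\Q .
\]
It does not depend on the model, and integrality is unaffected by finite extensions of $K$ (\cite{Sch00}, Section 1; \cite{Sch07}, Section 2).

\subsection{The regulator map}
Up to a non-zero constant, the real regulator $\reg(\xi)\in H^{1,1}(X(\C),\R)$ is determined by
\begin{equation}\label{regformula}
\reg(\xi)\cdot[\omega]=\sum_j\int_{C_j(\C)}\log|f_j|\,\omega
\end{equation}
for closed real $(1,1)$-forms $\omega$ (\cite{Bei}, \cite{CL05}). The regulator of a decomposable cycle lies in $\NS(X_\C)_\R$.

Let $X$ be defined over $\Q$. Complex conjugation preserves the orientation of $X(\C)$ and reverses that of curves. Hence $H^{1,1}(X)^-$ contains the classes of divisors over $\Q$ and the regulators of $(2,1)$-cycles over $\Q$. This defines (\ref{Bmap}).

\begin{lem}\label{euler}
If $b_1(X)=0$, then $\dim H^{1,1}(X)^-=1+\frac12\bigl(h^{1,1}(X)-\chi(X(\R))\bigr)$.
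\end{lem}
\begin{proof}
Conjugation interchanges $H^{2,0}$ and $H^{0,2}$. So the Lefschetz fixed point formula reads $\chi(X(\R))=2+h^{1,1}(X)-2\dim H^{1,1}(X)^-$.
\end{proof}

\subsection{Picard numbers in a family}
We use thin sets in the sense of Serre (\cite{Ser97}, Chapter 9; \cite{Ser08}, Chapter 3). The $K$-points of a non-empty Zariski open subset of $\A^M$ do not form a thin set. Neither do the rational points of a non-empty open subset of $\R^M$. The following is a variant of an argument of Terasoma \cite{Ter}.

\begin{lem}\label{picard}
Let $K$ be a number field and $B\subset\A^M_K\times\A^1_K$ a non-empty open subset. Consider a smooth projective family of surfaces over $B$ whose very general complex fiber has Picard number $\rho$. Let $\Omega\subset K^M$ be a set which is not thin, and choose a positive integer $m_\alpha$ for each $\alpha\in\Omega$. Then the points $(\alpha,1/m)\in B$ such that $\alpha\in\Omega$, $m_\alpha\mid m$, and the fiber has geometric Picard number $\rho$, are Zariski dense in $B$.
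\end{lem}
\begin{proof}
Let $\Pi$ be the image of $\pi_1(B)$ in the automorphism group of the second $\ell$-adic cohomology of a fiber. For $b\in B(K)$ outside a thin set $\Theta$, the Galois group at $b$ maps onto $\Pi$ (\cite{Ser97}, Section 10.6). A divisor class on the geometric fiber at such a point has a finite monodromy orbit. By the theorem of the fixed part, it remains a Hodge class on all fibers. So the geometric Picard number at $b$ is $\rho$.

Add to $\Theta$ the $K$-points of an arbitrary proper closed subset containing the complement of $B$. By Hilbert's irreducibility theorem, the slice $\{\e\in K:(\alpha,\e)\in\Theta\}$ is thin for all $\alpha$ outside a thin set, hence for some $\alpha\in\Omega$. A thin subset of $K$ meets $\Z$ in a set of density zero (\cite{Ser97}, Sections 9.4 and 9.7). So this slice does not contain all the numbers $1/(km_\alpha)$, $k\ge1$.
\end{proof}

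\section{Higher Chow cycles attached to nodes}
Let $C\subset X$ be an integral curve with a node $o$. Let $p,q$ be the points over $o$ on the normalization $\widetilde C$, and assume that they are rational over the base field. If $f$ is a function on $\widetilde C$ with
\begin{equation}\label{divf}
\div(f)=N(p-q),\qquad N\ge1,
\end{equation}
then $(C,f)$ is a $(2,1)$-cycle. This construction is well known; cf. \cite{Mul}, \cite{CL05}. In this section, we study the integrality and the regulator of such cycles.

\subsection{The integrality criterion}
Let all the above data be defined over a number field $K$. A bar denotes the closure of a point in a model.

\begin{prop}\label{intprop}
Let $\fX$ be a projective flat model of $X$ which is smooth over $\O_K$ along $\overline o$. Suppose that $\widetilde C\to X$ extends to a morphism $\fC\to\fX$, where $\fC$ is a projective flat model of $\widetilde C$, and that $f$ is a unit on $\fC-(\overline p\cup\overline q)$. Then $(C,f)$ is integral.
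\end{prop}
\begin{proof}
Take $\fY\to\fX$ as in Section 2.1. It is an isomorphism near $\overline o$, so we regard $\overline o\simeq\operatorname{Spec}\O_K$ as a closed subscheme of $\fY$. Let $\mathfrak D$ be the closure of $\widetilde C$ in $\fC\times_\fX\fY$, and let $\pi:\mathfrak D\to\fY$ be the projection, which is proper. Since $\overline p$ and $\overline q$ map to $\overline o$, the function $f$ is a unit on $\mathfrak D-\pi^{-1}(\overline o)$. Thus we have an element $\pi_*[f]$ in the middle term of the localization sequence
\[
G_1(\fY)\longrightarrow G_1(\fY-\overline o)\longrightarrow G_0(\overline o)=\Z\oplus\mathrm{Cl}(K).
\]
The $\Z$-component of its boundary is computed on the generic fiber and equals $N-N=0$. As the class group is finite, $\pi_*[f]$ lifts to an element $\gamma$ of $G_1(\fY)_\Q=K_1(\fY)_\Q$.

By the Riemann--Roch theorem, $\mathrm{ch}_2(\gamma|_X)$ and $(C,f)$ have the same restriction to $X-o$. The restriction $\CH^2(X,1)\to\CH^2(X-o,1)$ is injective, because $\CH^0(o,1)=0$. Hence $\mathrm{ch}_2(\gamma|_X)=(C,f)$.
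\end{proof}

Note that $\fX$ may be arbitrarily singular away from $\overline o$, and that we may use different models for different cycles on $X$.

\subsection{The limit formula}
We now work over $\C$. Let $\Delta$ be a small disc with coordinate $\e$.

\begin{defn}\label{nodaldef}
Let $\X=\{X_\e\}_{\e\in\Delta}$ be a flat family of surfaces in a fixed projective variety, and let $C_1,\dots,C_r$ be integral curves lying on every $X_\e$. We call this a \textit{nodal degeneration} if the following hold.
\begin{enumerate}[(i)]
\item The singular locus of $X_0$ consists of $r$ ordinary double points $o_1,\dots,o_r$.
\item The curve $C_i$ has a node at $o_i$ and does not contain $o_j$ for $j\neq i$.
\item Near $(o_i,0)$, the family is a hypersurface
\[
F(x,y)+w\,G(x,y,w,\e)=0,\qquad G(0,0,0,\e)=c\e,\quad c\neq0,
\]
where $o_i$ is the origin and $C_i$ is given by $F=w=0$.
\end{enumerate}
\end{defn}

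Degenerations of the supporting curve were used to detect regulators in \cite{CL05} and \cite{Asa14}. We need the following form of this idea.

\begin{prop}\label{limitprop}
Consider a nodal degeneration, and let $f_i$ be a function on $\widetilde C_i$ satisfying $(\ref{divf})$ for the node $o_i$. For all small $\e\neq0$, the surface $X_\e$ is smooth, and the regulators of $(C_1,f_1),\dots,(C_r,f_r)$ on $X_\e$ are linearly independent modulo the real span of the classes of line bundles on $\X$.
\end{prop}
\begin{proof}
We first resolve the family. Near $(o_i,0)$, the Morse lemma with parameters gives coordinates $(u,v,w,\e)$ in which $F+wG=uv+h(w,\e)$. Here $h$ is the critical value with respect to $(x,y)$. So $h(0,\e)=0$ and $\partial_wh(0,\e)=c\e$. Write $h=-wk$. Then $k(0,\e)=-c\e$, and $\partial_wk(0,0)\neq0$ by (i). Therefore $(u,v,w,k)$ are coordinates, $\X$ is given by
\[
uv=wk,
\]
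and $\e$ is a function of $(w,k)$ with both partial derivatives non-zero.

Let $\widetilde\X\to\X$ be the small resolution on which, near each $o_i$, the function $s=u/k=w/v$ becomes a map to $\P^1$. In the charts $(s,v,k)$ and $(1/s,u,w)$, the function $\e$ is a submersion. So $\widetilde\X\to\Delta$ is smooth after shrinking $\Delta$. Its central fiber is the minimal resolution of $X_0$, with exceptional curves $E_1,\dots,E_r$, and its other fibers are the $X_\e$.

The central fiber is projective, so we can choose K\"ahler metrics on the fibers depending smoothly on $\e$ (\cite{Voi}, Volume I, Section 9.3). Let $\omega_{j,\e}$ be the $(1,1)$-part of the harmonic form representing the parallel transport of $[E_j]$. It is closed and real, and it depends smoothly on $\e$. For a line bundle $L$ on $\X$, we have $c_1(L)\cdot[\omega_{j,\e}]=\deg(L|_{E_j})=0$. By (\ref{regformula}), it now suffices to prove
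\begin{equation}\label{limit}
\lim_{\e\to0}\frac1{\log|\e|}\int_{C_i}\log|f_i|\,\omega_{j,\e}=N_i\,(E_i\cdot E_j)=-2N_i\delta_{ij},
\end{equation}
where $\div(f_i)=N_i(p_i-q_i)$.

We may assume that $p_i$ is the branch $w=v=0$ and $q_i$ is the branch $w=u=0$. On the second branch $s=0$, and on the first $s=-u/(c\e)$. Hence the lift $\widetilde C_i\times\Delta\dashrightarrow\widetilde\X$ becomes holomorphic after blowing up the single point $(p_i,0)$. The exceptional curve maps isomorphically onto $E_i$.

Outside a fixed disc around $p_i$, the integral in (\ref{limit}) is $O(1)$. Inside this disc, $\log|f_i|=N_i\log|u|+O(1)$, and the pull-back of $\omega_{j,\e}$ is bounded by a constant multiple of
\[
|du\wedge d\overline u|+\frac{|ds\wedge d\overline s|}{(1+|s|^2)^2}.
\]
On the part $|u|\ge|\e|^{1/2}$, the second summand has mass $O(|\e|)$, so this part contributes $O(1)$. On the part $|u|\le|\e|^{1/2}$, write $\log|u|=\log|c\e|+\log|s|$. The term $\log|s|$ contributes $O(1)$. The integral of $\omega_{j,\e}$ over this part tends to $\int_{E_i}\omega_{j,0}=E_i\cdot E_j$. This proves (\ref{limit}).
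\end{proof}

\section{$K3$ surfaces of degree 2}
In this section, we use the rational curve lying over a bitangent of the branch sextic. Cycles on rational curves in double planes also appear in \cite{MS} and \cite{Sre}.

\subsection{Construction of the family}
Let $A$ be the affine space of pairs $\alpha=(s,h)$, where $s(x,y)$ is a linear form and $h(x,y,z)$ is a quintic form with $h(1,0,0)=0$. Define $X_{\alpha,\e}\subset\P(1,1,1,3)$ by
\begin{equation}\label{K3eq}
W^2=f_{\alpha,\e}:=y^2s^2(x^2-4y^2)+z(h+\e x^5).
\end{equation}
This family dominates the moduli space. Indeed, for a general sextic, take a bitangent as the line $z=0$ and one of its points of contact as $[1:0:0]$. Then complete the square in the residual quadratic factor and rescale $y$. In particular, a very general member has Picard number $1$.

Let $A^\circ$ be the Zariski open set on which $s(1,0)\neq0$ and the only singularity of $X_{\alpha,0}$ is an ordinary double point at $o=[1:0:0:0]$. It is non-empty by Bertini's theorem, since on the line $z=0$ we have $\partial_zf_{\alpha,0}=h$.

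For $\alpha\in A^\circ$, the curve $C=\{z=0\}$ has the normalization
\begin{equation}\label{K3param}
t\longmapsto[\,t^2+1:t:0:t\,(t^2-1)\,s(t^2+1,t)\,].
\end{equation}
It has a node at $o$ with branches $t=0,\infty$. So $\xi=(C,t)$ is a $(2,1)$-cycle. The family $\{X_{\alpha,\e}\}_\e$ is a nodal degeneration, with $w=z$ in the chart $x=1$.

\begin{lem}\label{K3int}
Let $\alpha\in A^\circ(\Q)$. If $m$ is sufficiently divisible, then $\xi$ is integral on $X_{\alpha,1/m}$.
\end{lem}
\begin{proof}
Choose a positive integer $M$ with $Ms\in\Z[x,y]$. Let $m=M^2m'$, where $m'$ is an integer such that $mh$ has integer coefficients. The substitution $W=W'/M$, $z=m'z'$ turns (\ref{K3eq}) into
\[
W'^2=y^2(Ms)^2(x^2-4y^2)+z'\bigl(m\,h(x,y,m'z')+x^5\bigr).
\]
This defines a model over $\Z$. It is smooth along $\overline o$, where the derivative of the right-hand side in $z'$ equals $1$. The forms $t_1^2+t_0^2$ and $t_0t_1$ have no common zero in any characteristic. So (\ref{K3param}) extends to a morphism from $\P^1_\Z$, and Proposition \ref{intprop} applies.
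\end{proof}

\subsection{The real locus}
\begin{prop}\label{K3real}
There is a non-empty open set $U\subset A(\R)$ such that $\chi(X_{\alpha,\e}(\R))=18$ for each $\alpha\in U$ and all sufficiently small real $\e\neq0$.
\end{prop}
\begin{proof}
The sextic
\[
f_*=(4y^2-x^2)(4z^2-y^2)(4x^2-z^2)
\]
defines six real lines with $15$ nodes. The set $\{f_*>0\}\subset\P^2(\R)$ consists of ten open discs. Indeed, all three factors are positive on four discs, and each pair of factors is negative on two discs.

A real sextic $f$ close to $f_*$ has, in an affine chart, one critical point near each node. Suppose that the $15$ critical values are non-zero. Then $\{f\ge0\}$ is obtained from ten closed discs by attaching a band at each node with positive critical value. If exactly one value is positive, then $\chi(\{f\ge0\})=9$. The real locus of $W^2=f$ is a double cover of this set branched along its boundary circles, so it has Euler characteristic $18$.

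Choose first $\kappa>0$ and then $\eta>0$ small, and put
\[
f_0=f_*-\eta g,\qquad g=z^2(x^2+y^2+z^2)^2+\kappa zy^5 .
\]
Since $f_*\equiv4x^2y^2(x^2-4y^2)\bmod z^2$, we have $f_0=f_{\alpha_0,0}$ for some $\alpha_0\in A(\R)$ with $s=2x$. At the $13$ nodes outside the line $z=0$ we have $g>0$, so the critical values of $f_0$ are negative. At $[0:1:0]$, the terms of $f_0$ of order at most two are $(4-\eta)z^2-16x^2-\eta\kappa z$. The critical value is $-\eta^2\kappa^2/16+O(\eta^3)$, which is also negative. These $14$ signs persist for $f_{\alpha,\e}$ with $(\alpha,\e)$ close to $(\alpha_0,0)$.

At $[1:0:0]$, the quadratic part of $f_0$ is $4y^2-(16+\eta)z^2$. So for $\alpha$ near $\alpha_0$, that of $f_{\alpha,0}$ is $\lambda(y+\mu z)^2-\nu z^2$ with $\lambda,\nu>0$. Adding $\e z$ gives the critical value $\e^2/(4\nu)+O(\e^3)$, which is positive.
\end{proof}

\begin{thm}\label{K3thm}
The $K3$ surfaces $X$ of degree $2$ over $\Q$ with geometric Picard number $1$, for which $\delta(X)=1$ and $(\ref{Bmap})$ is surjective, are Zariski dense in the moduli space.
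\end{thm}
\begin{proof}
Let $\Omega=A^\circ(\Q)\cap U$. For $\alpha\in\Omega$, choose $m_\alpha$ so that Proposition \ref{limitprop}, Lemma \ref{K3int} and Proposition \ref{K3real} apply to $X=X_{\alpha,1/m}$ whenever $m_\alpha\mid m$. By Lemma \ref{euler}, $H^{1,1}(X)^-$ has dimension $1+(20-18)/2=2$. It contains the polarization and the regulator of the integral cycle $\xi$, and these are independent. Hence (\ref{Bmap}) is surjective. By Lemma \ref{picard}, a Zariski dense set of these surfaces has geometric Picard number $1$, and for them $\delta(X)=1$.
\end{proof}

\section{Elliptic surfaces}
In this section, we fix $n\ge2$ and $1\le r\le n+1$, and we use $r$ nodal fibers. An elliptic surface of height $n$ is given in a fixed $\P^2$-bundle over $\P^1$ by
\[
y^2=x^3+a_2(t)x^2+a_4(t)x+a_6(t),\qquad\deg a_k\le kn .
\]
It has $b_1=0$ and $h^{1,1}=10n$. A very general one has Picard number $2$. This is classical for $n=2$; for $n\ge3$, see \cite{Cox}.

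\subsection{Construction of the family}
Let $A$ be the space of tuples $\alpha=(t_1,\dots,t_r,s_1,\dots,s_r,a,b,c,e)$, where the $t_i$ are distinct and $a,b,c,e$ are polynomials in $t$ with
\[
\deg a\le2n,\quad a(t_i)=s_i^2,\quad\deg b\le4n-r,\quad\deg c\le6n-2r,\quad\deg e\le r-1 .
\]
By interpolation, $A$ is an open subset of an affine space over $\Q$. Put $P=\prod_i(t-t_i)$, and define $X_{\alpha,\e}$ by
\begin{equation}\label{elleq}
y^2=x^3+ax^2+Pb\,x+P^2c+\e Pe .
\end{equation}
This family dominates the moduli space. Indeed, a general surface has $12n$ nodal fibers. After translating $x$ by a polynomial of degree less than $r$, the nodes of $r$ of them lie at $x=0$.

Let $A^\circ$ be the Zariski open set on which $s_ie(t_i)\neq0$ for all $i$, and the only singularities of $X_{\alpha,0}$ are ordinary double points at $o_i=(0,0,t_i)$. It is non-empty by Bertini's theorem, applied with varying $c$.

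For $\alpha\in A^\circ$, the fiber $C_i$ over $t_i$ is the nodal cubic $y^2=x^2(x+s_i^2)$. We put
\[
\xi_i=\left(C_i,\ \frac{y-s_ix}{y+s_ix}\right).
\]
The family $\{X_{\alpha,\e}\}_\e$ is a nodal degeneration, with $w=t-t_i$ near $o_i$.

\begin{lem}\label{ellint}
Let $\alpha\in A^\circ(\Q)$. If $m$ is sufficiently divisible, then $\xi_1,\dots,\xi_r$ are integral on $X_{\alpha,1/m}$.
\end{lem}
\begin{proof}
Fix $i$. Choose a positive integer $M$ with $S=Ms_i\in\Z$, and write $m=M^6m'$. Substitute
\[
x=x'/M^2,\qquad y=y'/M^3,\qquad t=t_i+\frac{m'\tau}{P'(t_i)e(t_i)} .
\]
Then (\ref{elleq}) becomes
\[
y'^2=x'^2(x'+S^2)+\tau+m'\tau\,R(x',\tau,m').
\]
Here $R$ is a polynomial with rational coefficients independent of $m'$, and $R(0,0,m')=0$. If $m'$ is a multiple of the denominators of $R$, we obtain a Weierstrass model over $\P^1_\Z$ which is smooth over $\Z$ along $\overline{o_i}$.

The normalization $u\mapsto(x',y')=(u^2-S^2,u(u^2-S^2))$ of $C_i$ extends to $\P^1_\Z$. Our function is $(u-S)/(u+S)$, which is a unit outside the sections $u=\pm S$. So Proposition \ref{intprop} applies.
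\end{proof}

The remaining ingredient is the following statement, which we prove in Section 5.2.

\begin{prop}\label{ellreal}
There is a non-empty open set $U\subset A(\R)$ such that $\chi(X_{\alpha,\e}(\R))=10n-2-2r$ for each $\alpha\in U$ and all sufficiently small real $\e\neq0$.
\end{prop}

\begin{thm}\label{ellthm}
The elliptic surfaces $X$ of height $n$ over $\Q$ with geometric Picard number $2$, for which $\delta(X)=r$ and $(\ref{Bmap})$ is surjective, are Zariski dense in the moduli space.
\end{thm}
\begin{proof}
Let $\alpha\in A^\circ(\Q)\cap U$, let $m$ be sufficiently divisible, and put $X=X_{\alpha,1/m}$. By Lemma \ref{euler} and Proposition \ref{ellreal}, $\dim H^{1,1}(X)^-=r+2$. By Proposition \ref{limitprop}, the zero section, a fiber and the regulators of $\xi_1,\dots,\xi_r$ form a basis of this space. The $\xi_i$ are integral by Lemma \ref{ellint}. Lemma \ref{picard} completes the proof.
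\end{proof}

\subsection{Proof of Proposition \ref{ellreal}}
The topological types of real elliptic surfaces were determined by Bihan and Mangolte \cite{BM}. We need surfaces with prescribed double points, so we give a direct construction.

Let $e_1,e_2,e_3$ be real polynomials. A \textit{crossing} is a real number at which exactly two of them agree. It is \textit{upper} if their common value exceeds the third value, and \textit{lower} otherwise.

\begin{lem}\label{crossing}
For each $n\ge1$ there are real polynomials $e_1,e_2,e_3$ of degree at most $2n$ with $n+1$ upper crossings and $5n-1$ lower crossings.
\end{lem}
Since there are $6n$ crossings, each difference $e_j-e_k$ then has degree $2n$ and simple real zeros.
\begin{proof}
For $n=1$, take $e_1=1-t^2$, $e_2=0$ and $e_3=t^2-1/4$. The crossings at $\pm1$ and $\pm1/2$ are lower, and those at $\pm\sqrt{5/8}$ are upper.

Suppose that we have a triple for $n$. We move an upper crossing to $t=0$, relabel, and subtract $e_2$ from all three polynomials. Then $e_2=0$, $e_3(0)=0$ and $e_1(0)<0$. For small $\theta>0$, put
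\[
\tilde e_1=(t^2-\theta^2)e_1,\qquad\tilde e_2=0,\qquad\tilde e_3=(t^2-\theta^2/4)e_3 .
\]
The $6n-1$ crossings other than $0$ persist and keep their types. Near $0$ there are seven crossings. At $t=0,\pm\theta/2$ we have $\tilde e_2=\tilde e_3<\tilde e_1$, so these three are lower. At $t=\theta$ we have $\tilde e_1=\tilde e_2$, and this crossing is upper exactly when $\tilde e_3<0$. At a point $t=\theta+O(\theta^2)$ we have $\tilde e_1=\tilde e_3$, and this crossing is upper exactly when $\tilde e_3>0$. The polynomial $\tilde e_3$ has the same non-zero sign at both points. So one of them is upper and the other is lower, and the same holds near $-\theta$. Altogether we gain one upper and five lower crossings.
\end{proof}

Take such a triple, let $t_1,\dots,t_r$ be $r$ of its upper crossings, and consider
\begin{equation}\label{realell}
y^2=(x-e_1)(x-e_2)(x-e_3)-\eta P^2
\end{equation}
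for small $\eta>0$. Translate $x$ so that the double root over each $t_i$ is $x=0$. The third root is then negative, so $a(t_i)>0$. Hence (\ref{realell}) is $X_{\alpha_0,0}$ for some $\alpha_0\in A(\R)$, where we take $e=1$.

All singular fibers of nearby surfaces lie near the crossings. Near a crossing, the cubic in $x$ has one critical point close to the double root. Let $v(t)$ be the critical value. The singular fibers are the zeros of $v$. For $\eta=0$, the function $v$ has a zero of order exactly two at the crossing. It is non-negative at a lower crossing and non-positive at an upper one. Passing to (\ref{realell}) replaces $v$ by $v-\eta P^2$. For $\alpha$ near $\alpha_0$ and small $\e\neq0$, we therefore have the following real singular fibers of $X_{\alpha,\e}$.
\begin{itemize}
\item Near a lower crossing, $v$ has two simple real zeros. Each real fiber is a circle together with an isolated point, and has Euler characteristic $1$.
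\item Near an upper crossing other than the $t_i$, the function $v$ has no real zero.
\item Near $t_i$, we have $v(t_i)=0$ and $v'(t_i)=\e P'(t_i)e(t_i)\neq0$. So the double zero splits into two simple real zeros. Each real fiber is a figure eight, and has Euler characteristic $-1$.
\end{itemize}
Smooth real fibers are unions of circles. Hence $\chi(X_{\alpha,\e}(\R))=2(5n-1)-2r$. \qed

\section{Surfaces in $\P^3$}
In this section, we fix $d\ge5$ and use a tangent plane section. Its normalization has genus $g=(d-1)(d-2)/2-1$, so the existence of a function satisfying (\ref{divf}) is now a non-trivial condition.

\subsection{Plane curves with a torsion node}
Let $V$ be the space of forms $F(x,y,z)$ of degree $d$ which are singular at $o=[0:0:1]$. Let $V^\circ$ be the open subset on which $o$ is a node and is the only singular point. For $F\in V^\circ$, the curve $C_F=\{F=0\}$ is irreducible. Let $p,q\in\widetilde C_F$ be the points over $o$.

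Locally on $V^\circ(\C)$, choose a normalized basis of holomorphic $1$-forms on $\widetilde C_F$. Let $\tau$ be the period matrix, and let $v\in\C^g$ be the vector of integrals from $q$ to $p$. Writing
\[
v=\beta'+\tau\beta,\qquad\beta',\beta\in\R^g,
\]
we obtain the \textit{Betti map} $F\mapsto(\beta',\beta)$; see \cite{ACZ} for its general theory. It takes a rational value exactly when $p-q$ is torsion.

Put $F_0=y^{d-1}z-x^d$, and define an affine subspace of $V$ by
\[
V'=F_0+\bigl\langle\,x^iy^jz^{d-i-j}\ :\ i+j\ge2,\ \ (d-1)i+dj<d(d-1)\,\bigr\rangle .
\]
Every $F\in V'$ satisfies
\begin{equation}\label{contract}
\lim_{\lambda\to\infty}\lambda^{-d(d-1)}F(\lambda^{d-1}x,\lambda^dy,z)=F_0 .
\end{equation}
We postpone the proof of the next proposition to Section 6.3.

\begin{prop}\label{betti}
The restriction of the Betti map to $V'\cap V^\circ$ is a submersion at some point.
\end{prop}

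We also use Rumely's theorem (\cite{Rum}, \cite{MB}) in the following form. Let $\mathfrak U$ be an integral separated scheme of finite type over $\O_K$ with geometrically irreducible generic fiber. If $\mathfrak U\to\operatorname{Spec}\O_K$ is surjective, then the points of $\mathfrak U$ with values in the ring of all algebraic integers are Zariski dense. The density comes from the approximation part of the theorem, applied at one finite place.

\begin{prop}\label{goodcurves}
There is a set of forms $F\in V^\circ$, Zariski dense in $\P(V)$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The divisor $p-q$ is torsion on $\widetilde C_F$.
\item The coefficients of $F$ lie in $\O_K$ for some number field $K$, and the reduction of $F$ modulo every prime of $K$ is absolutely irreducible.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{betti}, there is a non-empty open set $U\subset V^\circ(\C)$ on which the Betti map is a submersion whose fibers are connected and all meet $V'$. The fibers are complex manifolds, and those over $\Q^{2g}$ are dense in $U$. Each of the latter lies in an irreducible component $W$ of one of the varieties
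\[
T_N=\{F\in V^\circ:N(p-q)\sim0\},
\]
which are defined over $\Q$. The union of these components is Zariski dense in $V$. So it suffices to show that the forms satisfying (ii) are dense in each $\P(W)$.

The connected group of scalings $F\mapsto cF(\lambda x,\mu y,z)$ preserves $T_N$, hence also $W$. As $W$ meets $V'$, its closure contains $F_0$ by (\ref{contract}). Let $K$ be a field of definition of $W$. In the closure of $\P(W)$ in $\P(V)_{\O_K}$, let $\mathfrak U$ be the open subscheme of absolutely irreducible forms. The form $F_0$ is absolutely irreducible in every characteristic, so it is a section of $\mathfrak U\to\operatorname{Spec}\O_K$. Therefore Rumely's theorem applies. Finally, an integral point of projective space is represented by a primitive vector after a finite extension of the field.
\end{proof}

\subsection{Construction of the surfaces}
For $F\in V^\circ$, we consider the surfaces $F+wG=0$, where $G(x,y,z,w)$ is a form of degree $d-1$. If $G(o)\neq0$, such a surface is smooth along the plane $w=0$.

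\begin{lem}\label{NL}
For fixed $F\in V^\circ$ and very general $G$, the surface $F+wG=0$ has Picard number $1$.
\end{lem}
\begin{proof}
We adapt the proof of the Noether--Lefschetz theorem (\cite{Voi}, Volume II, Chapters 3 and 4). For general $G$, the threefold
\[
Y=\{F+wG=tw^d\}\subset\P^3\times\A^1
\]
is smooth, and each singular fiber of $Y\to\A^1$ has a single node. The complement of the irreducible divisor $C_F\times\A^1$ in $Y$ is $\A^3$. So $H^2(Y,\Q)$ is spanned by the hyperplane class. By the invariant cycle theorem, this class spans the monodromy invariants of the pencil. By the Picard--Lefschetz formula, the vanishing cycles therefore span the primitive cohomology of a smooth fiber.

Among the forms with $G(o)\neq0$, those defining a singular surface form an irreducible variety. Indeed, a singularity at a given point of $\A^3$ imposes four independent affine linear conditions on $G$. So the vanishing cycles are conjugate up to sign under the monodromy of the family of all $G$. It follows that the primitive cohomology is an irreducible representation. The primitive divisor classes on a very general member form a subrepresentation. It is proper because $p_g>0$, so it is zero.
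\end{proof}

\begin{thm}\label{P3thm}
Consider the smooth surfaces of degree $d$ over number fields which have geometric Picard number $1$ and carry an integral $(2,1)$-cycle whose regulator is not a multiple of the hyperplane class. They are Zariski dense in the space of all surfaces of degree $d$.
\end{thm}
\begin{proof}
Fix $F$ as in Proposition \ref{goodcurves}. Enlarge $K$ so that $p$, $q$ and a function $f$ satisfying (\ref{divf}) are defined over $K$. Let $\fC$ be the normalization of $\{F=0\}\subset\P^2_{\O_K}$. By (ii), each fiber of $\fC$ is irreducible of multiplicity one. So the vertical part of $\div(f)$ comes from a fractional ideal of $K$. Replace $f$ by a power, and divide by a constant, so that this part vanishes. Since $\fC$ is normal, $f$ is then a unit outside $\overline p\cup\overline q$.

For a form $H(x,y,z,w)$ of degree $d-1$ with $H(o)=0$, define
\[
X_{H,\e}:\quad F+w(H+\e z^{d-1})=0 .
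\]
By Bertini's theorem, this is a nodal degeneration with the curve $C_F$ for $H$ in a non-empty Zariski open set. Let $H$ be a $K$-point of this set, and let $m$ be sufficiently divisible. The substitution $w=mw'$ gives the model
\[
F+w'\bigl(mH(x,y,z,mw')+z^{d-1}\bigr)=0
\]
of $X_{H,1/m}$. It is smooth over $\O_K$ along $\overline o$ and receives a morphism from $\fC$. So $(C_F,f)$ is integral by Proposition \ref{intprop}. Its regulator is not a multiple of the hyperplane class, by Proposition \ref{limitprop}.

By Lemmas \ref{picard} and \ref{NL}, the closure of the set in the theorem contains all surfaces $F+wG=0$ with this $F$. By Proposition \ref{goodcurves}, the same holds for all $F\in V$. The closure is stable under $\mathrm{PGL}_4$, and every smooth surface has a tangent plane. Hence the closure is the whole space.
\end{proof}

\subsection{Proof of Proposition \ref{betti}}
We compute near a rational nodal curve in $V'$, in the chart $z=1$.

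Let $A(t)$ and $B(t)$ be monic polynomials of degrees $d-1$ and $d$. The curve $(x,y)=(A(t),B(t))$ is smooth at infinity. Give $x$ and $y$ the weights $d-1$ and $d$. Then the equation of the curve is $y^{d-1}-x^d$ plus terms of lower weight. For the monic Chebyshev polynomials, the curve has $g+1$ nodes and no other singularities. The same holds for nearby pairs $(A,B)$.

Consider two nodes with parameters $\{t_1,t_2\}$ and $\{t_3,t_4\}$. Since $d\ge5$, we may vary the coefficients of $t,t^2,t^3$ in $A$ and $B$. The equations $A(t_1)=A(t_2)$ and $A(t_3)=A(t_4)$ are independent conditions on these coefficients, and likewise for $B$. So every small displacement of $(t_1,\dots,t_4)$ comes from a small change of $(A,B)$. Thus the cross-ratio
\[
\frac{(t_1-t_3)(t_2-t_4)}{(t_1-t_4)(t_2-t_3)}
\]
is a non-constant holomorphic function of $(A,B)$. We choose $(A,B)$ so that none of these cross-ratios has absolute value $1$. After translating one node to $o$, we obtain a form $F_1\in V'$. Let $n_1,\dots,n_g$ be its other nodes, and let $u_j$ be the cross-ratio of $o$ and $n_j$.

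The nodes of an irreducible plane curve of degree $d$ impose independent conditions on polynomials of degree at most $d-3$. Multiplying by linear forms vanishing at $o$, we find polynomials $H_k$ of degree at most $d-2$ which are singular at $o$ and satisfy $H_k(n_j)=\delta_{jk}$. The family $F_1+\sum_k\lambda_kH_k$ lies in $V'$. The critical values $\zeta_1,\dots,\zeta_g$ near $n_1,\dots,n_g$ are local coordinates on this family, and the points with all $\zeta_j\neq0$ lie in $V^\circ$.

Normalizing at $o$ gives a family of stable curves of genus $g$ with two sections $p,q$, in which $\zeta_j$ smooths $n_j$. We normalize the holomorphic $1$-forms on the $g$ vanishing cycles. The standard degeneration formulas (\cite{Fay}, Chapter III) say that $v$ and
\[
\tau_{jk}-\delta_{jk}\frac{\log\zeta_j}{2\pi\sqrt{-1}}
\]
are holomorphic at $\zeta=0$, and that $\exp(2\pi\sqrt{-1}\,v_j(0))=u_j^{\pm1}$. In particular, $\operatorname{Im}v_j(0)\neq0$ for every $j$.

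We have $d\beta'+\tau\,d\beta=dv-(d\tau)\beta$. So the Betti map on this family is a local diffeomorphism wherever the complex linear map $dv-(d\tau)\beta$ is invertible. Take $\zeta_1=\dots=\zeta_g=\theta$ with $\theta>0$ small. Then
\[
\beta=(\operatorname{Im}\tau)^{-1}\operatorname{Im}v=\frac{2\pi}{|\log\theta|}\bigl(\operatorname{Im}v(0)+o(1)\bigr).
\]
In the basis $\zeta_k\,\partial/\partial\zeta_k$, the matrix of $dv-(d\tau)\beta$ is
\[
-\frac1{2\pi\sqrt{-1}}\operatorname{diag}(\beta_1,\dots,\beta_g)+O(\theta).
\]
Since $\theta|\log\theta|\to0$, this matrix is invertible for small $\theta$. \qed

\begin{thebibliography}{ABH26}

\bibitem[ABH26]{ABH}
A'Campo, L.; Bekki, H.; Horawa, A.
\textit{On a rank-two case of Beilinson's conjecture.}
arXiv:2612.03407.

\bibitem[ACZ20]{ACZ}
Andr\'e, Y.; Corvaja, P.; Zannier, U.
\textit{The Betti map associated to a section of an abelian scheme.}
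Invent. Math. \textbf{222} (2020), 161--202.

\bibitem[Asa13]{Asa13}
Asakura, M.
\textit{Real regulator on $K_1$ of elliptic surfaces.}
arXiv:1301.3625.

\bibitem[Asa14]{Asa14}
Asakura, M.
\textit{A simple construction of indecomposable higher Chow cycles in elliptic surfaces.}
arXiv:1402.0074.

\bibitem[Bei85]{Bei}
Beilinson, A.~A.
\textit{Higher regulators and values of $L$-functions.}
J. Soviet Math. \textbf{30} (1985), 2036--2070.

\bibitem[BM07]{BM}
Bihan, F.; Mangolte, F.
\textit{Topological types of real regular Jacobian elliptic surfaces.}
Geom. Dedicata \textbf{127} (2007), 57--73.

\bibitem[CL02]{CL02}
Chen, X.; Lewis, J.~D.
\textit{Noether--Lefschetz for $K_1$ of a surface, revisited.}
arXiv:math/0212315.

\bibitem[CL05]{CL05}
Chen, X.; Lewis, J.~D.
\textit{The Hodge-$\mathcal D$-conjecture for $K3$ and abelian surfaces.}
J. Algebraic Geom. \textbf{14} (2005), 213--240.

\bibitem[CP19]{CP}
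Cossart, V.; Piltant, O.
\textit{Resolution of singularities of arithmetical threefolds.}
J. Algebra \textbf{529} (2019), 268--535.

\bibitem[Cox90]{Cox}
Cox, D.~A.
\textit{The Noether--Lefschetz locus of regular elliptic surfaces with section and $p_g\ge2$.}
Amer. J. Math. \textbf{112} (1990), 289--329.

\bibitem[DJZ06]{DJZ}
Dokchitser, T.; de Jeu, R.; Zagier, D.
\textit{Numerical verification of Beilinson's conjecture for $K_2$ of hyperelliptic curves.}
Compos. Math. \textbf{142} (2006), 339--373.

\bibitem[Fay73]{Fay}
Fay, J.~D.
\textit{Theta functions on Riemann surfaces.}
Lecture Notes in Math. \textbf{352}, Springer, 1973.

\bibitem[LdJ14]{LdJ}
Liu, H.; de Jeu, R.
\textit{On $K_2$ of certain families of curves.}
arXiv:1402.4822.

\bibitem[MS23]{MS}
Ma, S.; Sato, K.
\textit{Higher Chow cycles on some $K3$ surfaces with involution.}
arXiv:2309.16132.

\bibitem[Mir81]{Mir}
Miranda, R.
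\textit{The moduli of Weierstrass fibrations over $\P^1$.}
Math. Ann. \textbf{255} (1981), 379--394.

\bibitem[MB89]{MB}
Moret-Bailly, L.
\textit{Groupes de Picard et probl\`emes de Skolem I, II.}
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 161--179, 181--194.

\bibitem[M\"ul97]{Mul}
M\"uller-Stach, S.
\textit{Constructing indecomposable motivic cohomology classes on algebraic surfaces.}
J. Algebraic Geom. \textbf{6} (1997), 513--543.

\bibitem[Rum86]{Rum}
Rumely, R.
\textit{Arithmetic over the ring of all algebraic integers.}
J. Reine Angew. Math. \textbf{368} (1986), 127--133.

\bibitem[Sat24]{Sat}
Sato, K.
\textit{Higher Chow cycles on $K3$ surfaces attached to plane quartics.}
arXiv:2408.09102.

\bibitem[Sch00]{Sch00}
Scholl, A.~J.
\textit{Integral elements in $K$-theory and products of modular curves.}
The arithmetic and geometry of algebraic cycles (Banff, 1998), 467--489, Kluwer, 2000.

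\bibitem[Sch07]{Sch07}
Scholl, A.~J.
\textit{Integral elements of $K$-theory and products of modular curves II.}
arXiv:0710.5453.

\bibitem[Ser97]{Ser97}
Serre, J.-P.
\textit{Lectures on the Mordell--Weil theorem.}
Third edition, Vieweg, 1997.

\bibitem[Ser08]{Ser08}
Serre, J.-P.
\textit{Topics in Galois theory.}
Second edition, A K Peters, 2008.

\bibitem[Sre24]{Sre}
Sreekantan, R.
\textit{Indecomposable motivic cycles on $K3$ surfaces of degree 2.}
arXiv:2401.01052.

\bibitem[Ter85]{Ter}
Terasoma, T.
\textit{Complete intersections with middle Picard number 1 defined over $\Q$.}
Math. Z. \textbf{189} (1985), 289--296.

\bibitem[Voi03]{Voi}
Voisin, C.
\textit{Hodge theory and complex algebraic geometry I, II.}
Cambridge University Press, 2002, 2003.

\end{thebibliography}
\end{document}
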